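\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem*{Cor}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\PP{\mathbb P}
\def\mm{\mathfrak m}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\lc}{lc}

\begin{document}

\title{\bf L\^e cycles, Milnor classes and local monodromy\footnote{{\it Key-words:} Non-isolated hypersurface singularities, L\^e numbers, Milnor classes, nearby cycles, multiplicity, \L ojasiewicz exponent, Bernstein--Sato polynomial. \newline {\it Mathematics Subject Classification.} Primary 32S50, 32S55, 32S15; Secondary 14B05, 14C17, 32S40.}}
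\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the L\^e numbers of a hypersurface singularity and the topology of its local Milnor fibrations determine each other up to finitely many possibilities, whatever the dimension of the singular set. Let $f$ be a germ in $n$ variables, and let $D$ be the degree of the minimal polynomial of the monodromy on its nearby cycles. We prove the sharp inequalities $|f|^{D-1}\le C|df|^{D}$ and $\sum_k\lambda^k(D-1)^k\le (D-1)^n$, where the $\lambda^k$ are the L\^e numbers, and we recover the Milnor fibration from the $D$-jet of $f$. Thus an embedded topological type contains only finitely many multiplicities, \L ojasiewicz exponents and L\^e numbers, and given L\^e numbers allow only finitely many Milnor fibrations. For a projective hypersurface, a single number obtained from the Milnor classes confines all the local Milnor fibrations to a finite list.
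\end{abstract}

\section*{Introduction}

Throughout this article $f:(\C^n,0)\to(\C,0)$ is a non-zero holomorphic germ, and nothing is assumed about the dimension of its critical set. We ask how much the L\^e cycles of $f$ and the topology of its Milnor fibres know about each other.

Consider first an isolated critical point. The Milnor number is then a topological invariant, and it bounds the order of determinacy of the germ. So the topology leaves finitely many choices for the multiplicity and for the other numerical invariants. In the opposite direction, a given Milnor number leaves finitely many choices for the Milnor fibration.

For arbitrary germs the role of the Milnor number is played by D.~Massey's L\^e numbers $\lambda^0,\dots,\lambda^{n-1}$, which count the handles in a decomposition of the Milnor fibre \cite{Massey}. For compact hypersurfaces it is played by the Milnor classes, which compare the Fulton--Johnson and the Schwartz--MacPherson classes \cite{PP}. R.~Callejas-Bedregal, M.~F.~Z.~Morgado and J.~Seade related the two notions in \cite{CMS} and its erratum. They drew from this the informal conclusion that the Milnor classes ought to determine the topology of the local Milnor fibres, and conversely.

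At the level of germs, no such statement holds literally. The singularities $A_4$ and $D_4$ have the same L\^e numbers and different Milnor fibrations. J.~Fern\'andez de Bobadilla showed in \cite{Bob} that the L\^e numbers are not invariants of the embedded topological type. Even O.~Zariski's question \cite{Zariski} on the topological invariance of the multiplicity, which has a positive answer in $\mu$-constant families of isolated singularities \cite{BP}, has been answered in the negative in the recent preprint \cite{OAI} (see also \cite{Sampaio}).

What one may still hope for is a finite ambiguity in both directions, as in the isolated case. There are two difficulties. A non-isolated singularity is never finitely determined. Moreover, the handles counted by the L\^e numbers can cancel almost completely: for every $a\geq1$ the Milnor fibre of $z_1z_3^a+z_2z_4^a$ is homotopy equivalent to $S^3$, with trivial monodromy.

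We overcome both difficulties with one invariant. The monodromy acts on the complex $\psi_f$ of nearby cycles, which gathers the Milnor fibres at all points near the origin. We denote by $D(f)$ the degree of the minimal polynomial of this action. It is a topological quantity (Lemma \ref{l:top}), and it is at most $n$ times the number of distinct eigenvalues of the local monodromies.

\medskip
Our main result is the following.

\begin{Thm}\label{main}
Let $f:(\C^n,0)\to(\C,0)$ be a non-zero holomorphic germ with a critical point at the origin. Let $\lambda^0,\dots,\lambda^{n-1}$ be its generic L\^e numbers and set $D=D(f)$.
\begin{enumerate}
\item[\rm (i)] There is a constant $C$ such that $|f|^{D-1}\le C\,|df|^{D}$ near the origin. In particular $\mult f\le D$.
\item[\rm (ii)] One has
$$D-1\;\le\;\sum_{k=0}^{n-1}\lambda^k \qquad\hbox{and}\qquad \sum_{k=0}^{n-1}\lambda^k\,(D-1)^k\;\le\;(D-1)^n .$$
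\item[\rm (iii)] Up to isomorphism of smooth fibre bundles, the Milnor fibration of $f$ belongs to a finite list that depends only on $n$ and $D$. If $g$ has the same $D$-jet as $f$ and $D(g)\le D$, then $f$ and $g$ have the same L\^e numbers and isomorphic Milnor fibrations.
\end{enumerate}
\end{Thm}

The inequalities are sharp for all $n$ and $D$ (Section \ref{s:extremal}). They give both finiteness statements, and a third one for the Bernstein--Sato polynomial $b_f$.

\begin{Cor}
Fix the number $n$ of variables.
\begin{enumerate}
\item[\rm (a)] The reduced germs of a given embedded topological type have only finitely many multiplicities, \L ojasiewicz exponents, L\^e numbers and Bernstein--Sato polynomials.
\item[\rm (b)] The germs with given L\^e numbers have only finitely many Milnor fibrations.
\item[\rm (c)] One always has $\deg b_f\geq\mult f$. The germs with a given Bernstein--Sato polynomial have only finitely many L\^e numbers and Milnor fibrations.
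\end{enumerate}
\end{Cor}

Statement (b) is about the Milnor fibration. We make no claim on the number of embedded topological types with given L\^e numbers.

Topological bounds for the multiplicity alone were available. By the results of N.~A'Campo and P.~Deligne in \cite{AC}, the Lefschetz number of the $k$-th iterate of the monodromy vanishes for $0<k<\mult f$. This gives $\mult f\le D$ unless all the Lefschetz numbers vanish, as they do in the example above. The log canonical threshold gives the weaker bound $\mult f\le nN$, where $N$ is the largest order of an eigenvalue (see \cite{Kollar, ELSV}). As far as we know, the other assertions of Theorem \ref{main} and of its corollary are new for non-isolated singularities.

\medskip
For compact hypersurfaces we obtain a precise form of the principle stated in \cite{CMS}.

\begin{Thm}\label{global}
Let $M$ be a compact complex manifold of dimension $n$, and let $Z$ be the reduced hypersurface defined by a section of a very ample line bundle $L$. Let ${\cal M}_k(Z)$ be its Milnor classes and set
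$$\ell(Z)=\sum_{k\geq0}(-2)^k\int_Z c_1(L)^k\cap{\cal M}_k(Z).$$
Then every local equation $f$ of $Z$, at any point, satisfies $D(f)\le 1+\ell(Z)$. Hence all the local Milnor fibrations of $Z$, and all its local L\^e numbers, belong to finite lists that depend only on $n$ and on the integer $\ell(Z)$.
\end{Thm}

The lists do not depend on $M$, nor on the degree of $Z$. A version for arbitrary line bundles on projective manifolds is given in Section \ref{s:classes}.

\medskip
The proofs pass through the \L ojasiewicz exponent $q(f)$, the least $q$ such that $|df|\geq c|f|^{1-1/q}$ near the origin. In Section \ref{s:nearby} we introduce $D(f)$ and recall the description of the nearby cycles by $\cal D$-modules. In Section \ref{s:le} we bound the L\^e numbers in terms of $q(f)$. The point there is that only those divisors contribute which are not Legendrian. This extends the use of polar quotients in B.~Teissier's work \cite{Teissier}, and it relies on the description of the L\^e numbers by T.~Gaffney and R.~Gassler \cite{GG}. In Section \ref{s:fibrations} we show that a bound for $q(f)$ allows us to read the Milnor fibration from a jet, in the spirit of the Kuiper--Kuo theorem \cite{Kuo}.

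The link with the topology is the Main Lemma of Section \ref{s:main}, which says that $q(f)\le D(f)$. We prove it by taking leading terms in the equation satisfied by the monodromy. The ideals that appear are the microlocal, or higher, multiplier ideals of M.~Saito and of C.~Schnell and R.~Yang \cite{SY}. A precursor is the computation in \cite{SKKO} of the degree of the microlocal $b$-function along a good Lagrangian.

Theorem \ref{global} is proved in Section \ref{s:classes}, and Section \ref{s:extremal} treats the cases of equality.

\section{Nearby cycles}\label{s:nearby}

We write $\cal O$ for the local ring of $\C^n$ at the origin and $\mm$ for its maximal ideal. We set $f_i=\partial f/\partial z_i$ and $J=(f_1,\dots,f_n)$. Let $X$ be a small ball around the origin, and let $Z=f^{-1}(0)\subset X$. We take $X$ so small that the critical set $\Sigma$ of $f$ lies in $Z$.

Let $p:\widetilde X=\{(z,w): f(z)=e^{w}\}\to X$ be the infinite cyclic covering of $X\setminus Z$. The complex of nearby cycles is $\psi_f=(Rp_*\C_{\widetilde X})|_Z$, and the deck transformation induces its monodromy $T$. The complex $\phi_f$ of vanishing cycles is the cone of $\C_Z\to\psi_f$. The complexes $\psi_f[n-1]$ and $\phi_f[n-1]$ are perverse, and $T-1$ factors as $\psi_f\to\phi_f\to\psi_f$, compatibly with the monodromies. We refer to \cite{Dimca} for this material.

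\begin{definition}
The number $D(f)$ is the least degree of a non-zero polynomial $P$ such that the endomorphism $P(T)$ of $\psi_f$ vanishes on some neighbourhood of the origin.
\end{definition}

This minimal polynomial has rational coefficients. Its roots are the eigenvalues of the Milnor monodromies at the points of $Z$ arbitrarily close to the origin. By the monodromy theorem they are roots of unity, and each has multiplicity at most $n$.

\begin{lemma}\label{l:top}
Let $f$ be reduced, with $r$ irreducible factors. As $g$ runs over the reduced germs such that $(\C^n,g^{-1}(0),0)$ is homeomorphic to $(\C^n,Z,0)$, the number $D(g)$ takes at most $2^{r-1}$ values. In particular it is constant if $f$ is irreducible.
\end{lemma}

\begin{proof}
Let $\Phi$ be such a homeomorphism, and let $X$ be a Milnor ball for $f$ on which it is defined. The pair $(\psi_g,T)$ is built from the covering classified by $[dg/2\pi ig]$. So $\Phi^*(\psi_g,T)$ is determined by the class $\Phi^*[dg/2\pi ig]\in H^1(X\setminus Z;\Z)$.

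The group $H_1(X\setminus Z;\Z)$ is generated by one meridian for each component of $Z$. The preimage under $\Phi$ of the singular set of $g^{-1}(0)$ is nowhere dense in $Z$. So each component of $Z$ has a smooth point that is sent to a smooth point. There $\Phi$ takes a meridian to a meridian, up to sign. Hence our class has value $\pm1$ on each meridian, which leaves $2^r$ possibilities. Opposite classes give inverse monodromies, and so the same degree.
\end{proof}

We now recall the description of $\psi_f$ by $\cal D$-modules, working with stalks at the origin. Let $\cal D$ be the ring of germs of differential operators, and let
$${\cal B}=\bigoplus_{k\geq0}{\cal O}\,\partial_t^k\delta,\qquad F_k{\cal B}=\bigoplus_{j\le k}{\cal O}\,\partial_t^j\delta$$
be the module of the graph of $f$, with its filtration. The operators $\partial_i=\partial/\partial z_i$ and $t$ act by
\begin{equation}\label{action}
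\partial_i(g\,\partial_t^k\delta)=(\partial_ig)\,\partial_t^k\delta-f_ig\,\partial_t^{k+1}\delta,\qquad
t(g\,\partial_t^k\delta)=fg\,\partial_t^k\delta-kg\,\partial_t^{k-1}\delta .
\end{equation}
Note that $t$ is injective. Put $s=-\partial_tt$, so that $st=t(s-1)$. The Bernstein--Sato polynomial $b_f$ is the minimal polynomial of $s$ on ${\cal D}[s]\delta/t{\cal D}[s]\delta$.

\begin{theorem}[Kashiwara \cite{Ka76, Ka83}, Malgrange \cite{Mal}, Saito \cite{Sa88}]\label{t:V}
There is an exhaustive decreasing filtration of $\cal B$ by ${\cal D}[s]$-submodules $V^\alpha$, discretely indexed by $\Q$, with the following properties.
\begin{enumerate}
\item[\rm (a)] $tV^\alpha\subset V^{\alpha+1}$, with equality if $\alpha>0$, and $s+\alpha$ is nilpotent on $\gr_V^\alpha=V^\alpha/V^{>\alpha}$. Moreover $V^k\subset{\cal D}[s]\delta\subset V^{>0}$ for $k\gg0$.
\item[\rm (b)] Under the Riemann--Hilbert correspondence, $\bigoplus_{0<\alpha\le1}\gr_V^\alpha$ corresponds to $\psi_f[n-1]$, and $\exp(2\pi is)$ corresponds to $T$ or $T^{-1}$, according to the convention.
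\item[\rm (c)] The filtration $F$ induces a good filtration on each of the $\cal D$-modules $\gr_V^\alpha$, $0<\alpha\le 1$.
\end{enumerate}
\end{theorem}

Part (c) says that the Hodge filtration of the nearby cycles is a good filtration. It is the only input from Hodge theory that the Main Lemma needs.

\begin{lemma}\label{l:minpoly}
Let ${\cal N}=V^{>0}$. The minimal polynomial of $s$ on ${\cal N}/t{\cal N}$ has degree $D(f)$. Moreover $D(f)\le\deg b_f$.
\end{lemma}

\begin{proof}
By (a), ${\cal N}/t{\cal N}=V^{>0}/V^{>1}$. Its decomposition into generalized eigenspaces of $s$ identifies it with $\bigoplus_{0<\alpha\le1}\gr^\alpha_V$. Let $e_\alpha$ be the order of nilpotency of $s+\alpha$ on $\gr_V^\alpha$. The minimal polynomial of $s$ has degree $\sum e_\alpha$. This equals $D(f)$ by (b), since the numbers $e^{2\pi i\alpha}$, $0<\alpha\le1$, are distinct.

For the second claim, note that $b_f(s+j)$ maps $t^j{\cal D}[s]\delta$ into $t^{j+1}{\cal D}[s]\delta$. So for $k\gg0$ the product $\prod_{j=0}^{k}b_f(s+j)$ maps $V^{\alpha+k}$ into $V^{>k+1}$, and thus annihilates $\gr_V^{\alpha+k}$. The isomorphism $t^k:\gr_V^\alpha\to\gr_V^{\alpha+k}$ shows that $s+\alpha+k$ has order $e_\alpha$ on this module. Hence $e_\alpha$ is at most the number of roots of $b_f$ in $-\alpha+\Z$, counted with multiplicity. Summing over $\alpha$ ends the proof.
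\end{proof}

\section{L\^e cycles}\label{s:le}

In this section $f$ has a critical point at the origin. Let $g_0,\dots,g_{n-1}$ be general linear combinations of the partial derivatives of $f$. Starting from $\Gamma^n=[X]$, the polar cycles $\Gamma^k$ and the L\^e cycles $\Lambda^k$ are the germs of $k$-cycles defined by
$$\Gamma^{k+1}\cdot V(g_k)=\Gamma^k+\Lambda^k,\qquad 0\le k\le n-1,$$
where $\Lambda^k$ collects the components contained in $\Sigma$. The generic L\^e numbers are the multiplicities $\lambda^k=\mult_0\Lambda^k$ (see \cite{Massey, GG}). We also set $\gamma^k=\mult_0\Gamma^k$, so that $\gamma^n=1$ and $\gamma^0=0$.

The characteristic cycle of the perverse sheaf $\phi_f[n-1]$ has the form $\sum_Sm_S[T^*_SX]$, where $S$ runs over finitely many irreducible germs in $\Sigma$ and $m_S>0$. We need two known facts about it. First, $\Lambda^k=\sum_Sm_S[P_k(S)]$, where $P_k(S)$ is the $k$-dimensional polar variety of $S$ and $P_{\dim S}(S)=S$ \cite[Corollary 10.15]{Massey}. Second, the exceptional divisor of the blow up of $J$, viewed in $\PP T^*X$, is the cycle $\sum_Sm_S[\PP T^*_SX]$ (see \cite{PP} and the references there).

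\begin{lemma}\label{l:length}
One has $D(f)-1\le\sum_Sm_S\le\sum_k\lambda^k$.
\end{lemma}

\begin{proof}
Since $T-1$ factors through $\phi_f$, the number $D(f)-1$ is at most the degree of the minimal polynomial of $T$ on $\phi_f$. This degree is at most the length of the germ of the perverse sheaf $\phi_f[n-1]$. Every simple constituent contributes at least one to $\sum m_S$, which gives the first inequality. The second follows from the formula for $\Lambda^k$.
\end{proof}

\begin{definition}
The {\it \L ojasiewicz exponent} $q(f)$ is the least real number $q\geq1$ such that, for some $c>0$,
\begin{equation}\label{loj}
|df|\geq c\,|f|^{1-1/q}\quad\hbox{near the origin.}
\end{equation}
\end{definition}

By \cite{LJT} this minimum exists, and $1-1/q(f)$ is the largest of the ratios $v(J)/v(f)$, where $v$ is the order along a component of the exceptional divisor of the normalized blow up of $J$. Inequality (\ref{loj}) gives
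\begin{equation}\label{val}
v(J)\le(1-1/q)\,v(f)
\end{equation}
for the order $v$ along any divisor or arc over the origin. Taking for $v$ the order at the origin, we find
\begin{equation}\label{mq}
\mult f\le q(f).
\end{equation}

Let $\pi:Y\to X$ be a proper modification with $Y$ smooth, such that $\mm{\cal O}_Y$ and $J{\cal O}_Y$ are invertible. Then
$$\sigma=[z_1:\dots:z_n]\quad\hbox{and}\quad\tau=[f_1:\dots:f_n]$$
are holomorphic maps from $Y$ to $\PP^{n-1}$ and to its dual $\check\PP^{n-1}$. The irreducible components $E$ of $\pi^{-1}(0)$ are compact divisors. Let $v_E$ be the order along $E$. With $h$ denoting the hyperplane classes, set
$$e_k(E)=\int_E\sigma^*h^k\cup\tau^*h^{n-1-k}\;\geq 0 .$$

\begin{lemma}\label{l:segre}
For $0\le k\le n-1$ one has
$$\gamma^{k+1}=\sum_Ee_k(E)\,v_E(\mm)\qquad\hbox{and}\qquad\lambda^k+\gamma^k=\sum_Ee_k(E)\,v_E(J).$$
\end{lemma}

\begin{proof}
The cycle $\Gamma^{k+1}$ is the closure of $V(g_{k+1},\dots,g_{n-1})\setminus\Sigma$. So it is the direct image of $\tau^{-1}(A)$, where $A$ is a general linear subspace of codimension $n-1-k$. Let $H\subset\C^n$ be a general vector subspace of codimension $k$, and let $C=\tau^{-1}(A)\cap\sigma^{-1}(\PP H)$. By Bertini's theorem, near $\pi^{-1}(0)$ the set $C$ is a smooth curve that meets each $E$ transversally in $e_k(E)$ general points, and $\pi_*C=\Gamma^{k+1}\cdot H$.

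Cutting with $H$ preserves the multiplicities of our cycles. Hence $\gamma^{k+1}$ is the sum of the orders of $\mm$ along the branches of $C$ at $\pi^{-1}(0)$. Likewise $\lambda^k+\gamma^k=(\Gamma^{k+1}\cdot H\cdot V(g_k))_0$ is the sum of the orders of $g_k$. Since $g_k$ is general, its order along each branch is that of $J$.
\end{proof}

The next lemma is a form of the familiar fact that limits of secants and tangents give rise to Legendrian varieties.

\begin{lemma}\label{l:legendre}
If $e_k(E)>0$ for some $k$, then $v_E(J)\le(q(f)-1)\,v_E(\mm)$.
\end{lemma}

\begin{proof}
Put $a=v_E(J)$ and $b=v_E(\mm)$. We claim that $v_E(f)\le a+b$.

Near a general point of $E$, let $y$ be a coordinate with $E=\{y=0\}$. Write $z_i=y^b\omega_i$ and $f_i=y^a\xi_i$, so that $\sigma=[\omega]$ and $\tau=[\xi]$. Then
$$\pi^*df=y^{a+b}\Big(b\,(\xi\cdot\omega)\,\frac{dy}{y}+\xi\cdot d\omega\Big).$$
Suppose that $v_E(f)>a+b$. Then $\pi^*df\in y^{a+b+1}\,\Omega^1_Y(\log E)$, so the form in parentheses lies in $y\,\Omega^1_Y(\log E)$. Taking its residue gives $\xi\cdot\omega=0$ on $E$. Restricting it to $E$ then gives $\xi\cdot d\omega|_E=0$.

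So $(\sigma,\tau)(E)$ lies in the incidence variety $\{\xi\cdot\omega=0\}=\PP T^*\PP^{n-1}$, and it is tangent to the contact structure. This variety has dimension $2n-3$, hence $(\sigma,\tau)(E)$ has dimension at most $n-2$. Then all the $e_k(E)$ vanish, a contradiction. The claim is proved.

Now (\ref{val}) gives $a\le(1-1/q)(a+b)$ with $q=q(f)$, that is, $a\le(q-1)b$.
\end{proof}

\begin{proposition}\label{p:le}
Let $q\geq q(f)$ be a real number.
\begin{enumerate}
\item[\rm (a)] One has $\lambda^k+\gamma^k\le(q-1)\gamma^{k+1}$ for all $k$, and
$$\sum_{k=0}^{n-1}\lambda^k(q-1)^k\le(q-1)^n .$$
\item[\rm (b)] If $q$ is an integer, $g-f\in\mm^{q+1}$ and $q(g)\le q$, then $f$ and $g$ have the same L\^e numbers.
\end{enumerate}
\end{proposition}

\begin{proof}
The first inequality in (a) follows from Lemmas \ref{l:segre} and \ref{l:legendre}. Multiply it by $(q-1)^k$ and sum over $k$. The terms in $\gamma^1,\dots,\gamma^{n-1}$ cancel, which leaves the second inequality.

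For (b), choose $Y$ so that the Jacobian ideal $J'$ of $g$ also becomes invertible. Suppose that $e_k(E)>0$ for $f$. For every $i$ we have
$$v_E(J)\le(q-1)\,v_E(\mm)<q\,v_E(\mm)\le v_E\big(\partial_i(g-f)\big).$$
So $v_E(J')=v_E(J)$, and the maps $\tau$ of $f$ and of $g$ agree on $E$. The same holds with $f$ and $g$ exchanged. Hence the sums in Lemma \ref{l:segre} are the same for the two germs, and these sums determine the $\lambda^k$.
\end{proof}

\begin{corollary}\label{c:discrete}
For fixed $n$, the exponent $q(f)$ takes only finitely many values in any bounded interval.
\end{corollary}

\begin{proof}
Write $1-1/q(f)=v(J)/v(f)$ for a component of the exceptional divisor of the normalized blow up of $J$. This component lies over some $\PP T^*_SX$, so $v(J)\le m_S\le\sum\lambda^k$. By Proposition \ref{p:le} this is at most $(q(f)-1)^n$, because $q(f)\geq2$. For the same reason $v(f)\le2v(J)$. So both integers are bounded.
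\end{proof}

\section{Milnor fibrations}\label{s:fibrations}

Let $B_\varepsilon$ be the closed ball of radius $\varepsilon$. For $z\neq0$ we write $d^\perp f(z)$ for the restriction of $df(z)$ to the complex hyperplane orthogonal to $z$.

Call a function $P$, holomorphic near $B_\varepsilon$, {\it $(\varepsilon,\eta)$-regular} if $dP\neq0$ on $B_\varepsilon\cap\{|P|=\eta\}$ and $d^\perp P\neq0$ on $\partial B_\varepsilon\cap\{|P|=\eta\}$. By Ehresmann's theorem,
$$P/\eta:\;B_\varepsilon\cap\{|P|=\eta\}\longrightarrow S^1$$
is then a smooth fibre bundle, and a smooth path of $(\varepsilon,\eta)$-regular functions gives isomorphic bundles. If $\varepsilon$ is small and $f$ is $(\varepsilon,\eta')$-regular for all $0<\eta'\le\eta$, the bundle of $f$ is its {\it Milnor fibration}.

Usually $\eta$ is only known to be very small compared with $\varepsilon$. We show that a bound for $q(f)$ allows us to take it large.

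\begin{lemma}\label{l:angle}
Let $q\geq q(f)$ be an integer. There is $c_1>0$ such that $|d^\perp f(z)|\geq c_1|df(z)|$ for all $z$ near the origin with $0<|f(z)|\le|z|^{q+1/2}$.
\end{lemma}

\begin{proof}
Let $df(z)\cdot z=\sum z_if_i(z)$, so that $|z|^2|d^\perp f|^2=|z|^2|df|^2-|df\cdot z|^2$. If the lemma fails, the origin of $\C^n\times\mathbb R$ is in the closure of the semianalytic set
$$\big\{(z,\kappa):\;0<|f|^4\le|z|^{4q+2},\quad|df\cdot z|^2\geq(1-\kappa^2)\,|z|^2|df|^2\big\}.$$
The curve selection lemma gives a real analytic arc $(z(\rho),\kappa(\rho))$ that starts at the origin and lies in this set for $\rho>0$. Along it $|df\cdot z|\sim|z|\,|df|$.

Let $b=\ord z(\rho)$. Then $\rho z'(\rho)=bz(\rho)+o(|z|)$, and therefore
$$\rho\,\frac{d}{d\rho}f(z(\rho))=b\,df\cdot z+o(|z|\,|df|).$$
It follows that $\ord f=b+\ord df$. By (\ref{val}) we get $\ord f\le b+(1-1/q)\ord f$, that is, $\ord f\le qb$. But the arc satisfies $\ord f\geq(q+1/2)b$, a contradiction.
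\end{proof}

\begin{proposition}\label{p:jet}
Let $q\geq q(f)$ be an integer, and let $P$ be the Taylor polynomial of $f$ of degree $q$. For every small $\varepsilon$, and $\eta=\frac12\varepsilon^{q+1/2}$, the polynomial $P$ is $(\varepsilon,\eta)$-regular and its bundle is isomorphic to the Milnor fibration of $f$.
\end{proposition}

\begin{proof}
By (\ref{loj}) and Lemma \ref{l:angle}, $f$ is $(\varepsilon,\eta')$-regular for all $0<\eta'\le\eta$. So its bundle for $(\varepsilon,\eta)$ is the Milnor fibration. It remains to see that $f-\rho R$ is $(\varepsilon,\eta)$-regular for $0\le\rho\le1$, where $R=f-P$.

On $B_\varepsilon$ we have $|R|\le C\varepsilon^{q+1}$ and $|dR|\le C\varepsilon^q$. Let $z\in B_\varepsilon$ be a point with $|f-\rho R|=\eta$. For small $\varepsilon$ we get $\eta/2\le|f(z)|\le2\eta$. Since $(q+\frac12)(1-\frac1q)\le q-\frac12$, inequality (\ref{loj}) gives
$$|df(z)|\geq c_2\,\varepsilon^{q-1/2},$$
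with $c_2>0$ independent of $\varepsilon$. If moreover $|z|=\varepsilon$, then $|f(z)|\le|z|^{q+1/2}$, and Lemma \ref{l:angle} gives $|d^\perp f(z)|\geq c_1c_2\,\varepsilon^{q-1/2}$. For small $\varepsilon$ both lower bounds exceed $C\varepsilon^q\geq|dR(z)|$, as required.
\end{proof}

\begin{corollary}\label{c:finite}
Given integers $n$ and $q$, the germs in $n$ variables with $q(f)\le q$ have finitely many Milnor fibrations, up to isomorphism. Two such germs with the same $q$-jet have isomorphic Milnor fibrations.
\end{corollary}

\begin{proof}
The second claim is immediate from Proposition \ref{p:jet}. For the first, replace $P(z)$ by $P(\varepsilon z)/\eta$. We see that the Milnor fibration of $f$ is the bundle of a $(1,1)$-regular polynomial of degree at most $q$. These polynomials form an open semialgebraic subset of a finite dimensional vector space. It has finitely many connected components, and the isomorphism class of the bundle is constant on each of them.
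\end{proof}

\section{L\^e cycles via monodromy}\label{s:main}

We now come to the proof of Theorem \ref{main}. The key step is:

\begin{lemma}[{\bf Main Lemma}]\label{l:main}
Let $D=D(f)$. Then $f^{D-1}$ is integral over the ideal $J^D$. Hence $q(f)\le D(f)$.
\end{lemma}

\begin{proof}
For $u\in F_k{\cal B}$, let $\lc_k(u)\in{\cal O}$ be the coefficient of $\partial_t^k\delta$ in $u$. By (\ref{action}),
\begin{equation}\label{lead}
\lc_k(tu)=f\lc_k(u),\qquad\lc_{k+1}(su)=-f\lc_k(u),\qquad\lc_{k+1}(\partial_iu)=-f_i\lc_k(u).
\end{equation}
Since $f\neq0$, the first formula shows that
\begin{equation}\label{strict}
tu\in F_k{\cal B}\;\Longrightarrow\;u\in F_k{\cal B}.
\end{equation}
Let ${\cal N}=V^{>0}$ and consider the ideals
$$I_k=\lc_k({\cal N}\cap F_k{\cal B})\subset{\cal O}.$$
They are non-zero, because $t^l\partial_t^k\delta\in{\cal N}$ for $l\gg0$. By (\ref{lead}) we have $JI_k\subset I_{k+1}$.

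We first show that
\begin{equation}\label{stable}
I_{k+1}=JI_k\quad\hbox{for }k\gg0 .
\end{equation}
Give ${\cal N}/t{\cal N}$ the filtration induced by $F$. By (\ref{strict}) and (\ref{lead}), its $k$-th graded piece is $I_k/fI_k$, and the symbol of $\partial_i$ acts as multiplication by $-f_i$. The module ${\cal N}/t{\cal N}$ is a finite iterated extension of the $\gr_V^\alpha$ with $0<\alpha\le1$. So this filtration is good, by Theorem \ref{t:V}(c). Hence $I_{k+1}=JI_k+fI_{k+1}$ for $k\gg0$, and Nakayama's lemma gives (\ref{stable}).

Now let $P(s)$ be the monic minimal polynomial of $s$ on ${\cal N}/t{\cal N}$. It has degree $D$ by Lemma \ref{l:minpoly}. Take $g\in I_k$, say $g=\lc_k(u)$ with $u\in{\cal N}\cap F_k{\cal B}$. Then $P(s)u=tu'$ for some $u'\in{\cal N}$. Since $P(s)u\in F_{k+D}{\cal B}$, we have $u'\in F_{k+D}{\cal B}$ by (\ref{strict}). Comparing leading coefficients, we obtain
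$$(-f)^Dg=f\lc_{k+D}(u').$$
Thus $f^{D-1}I_k\subset I_{k+D}$. Together with (\ref{stable}), this gives
$$f^{D-1}I_k\subset J^DI_k\quad\hbox{for }k\gg0 .$$
As $I_k$ is a non-zero finitely generated ideal of a domain, the determinant trick shows that $f^{D-1}$ is integral over $J^D$. An equation of integral dependence yields $|f|^{D-1}\le C|df|^D$ near the origin, which is (\ref{loj}) with $q=D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Statement (i) is the Main Lemma together with (\ref{mq}). The first inequality in (ii) is Lemma \ref{l:length}, and the second is Proposition \ref{p:le}(a) with $q=D$. In (iii), the Main Lemma gives $q(f)\le D$ and $q(g)\le D$. So Corollary \ref{c:finite} and Proposition \ref{p:le}(b) apply.
\end{proof}

Our inequalities fit into the chain
\begin{equation}\label{chain}
\mult f\;\le\;q(f)\;\le\;D(f)\;\le\;1+\sum_k\lambda^k\;\le\;1+(q(f)-1)^n ,
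\end{equation}
valid for every germ with a critical point at the origin. So there is only one notion of boundedness for hypersurface singularities of a given dimension:

\begin{theorem}\label{t:bounded}
For a set of non-zero germs $f:(\C^n,0)\to(\C,0)$, the following conditions are equivalent.
\begin{enumerate}
\item[\rm (a)] The L\^e numbers are bounded.
\item[\rm (b)] The numbers $D(f)$ are bounded.
\item[\rm (c)] The \L ojasiewicz exponents $q(f)$ are bounded.
\item[\rm (d)] There is a finite list that contains, for each $f$, the Milnor fibrations at all the points of $f^{-1}(0)$ close enough to the origin.
\item[\rm (e)] There is a finite set that contains, for each $f$, the eigenvalues of the monodromy at all the points of $f^{-1}(0)$ close enough to the origin.
\item[\rm (f)] Only finitely many Bernstein--Sato polynomials occur.
\end{enumerate}
\end{theorem}

\begin{proof}
We may discard the smooth germs. Conditions (a), (b) and (c) are equivalent by (\ref{chain}). Inequality (\ref{loj}) persists at nearby points, so (c) implies (d) by Corollary \ref{c:finite}. Clearly (d) implies (e).

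The roots of $b_f$ are rational, and if $\alpha$ is a root then $e^{2\pi i\alpha}$ is an eigenvalue of a local monodromy near the origin \cite{Ka76, Mal}. They lie in $[-n,0)$ and have multiplicity at most $n$ \cite{Sa94}. So (e) implies (f). Finally (f) implies (b) by Lemma \ref{l:minpoly}.
\end{proof}

The corollary stated in the introduction follows. In case (a) the numbers $D(f)$ are bounded by Lemma \ref{l:top}, and we apply Theorem \ref{t:bounded}, inequality (\ref{mq}) and Corollary \ref{c:discrete}. Cases (b) and (c) are contained in Theorem \ref{t:bounded}, except for the inequality $\mult f\le\deg b_f$, which follows from (\ref{chain}) and Lemma \ref{l:minpoly}.

\begin{remark}
The reduced Betti numbers of the Milnor fibre satisfy $\tilde b_{n-1-k}\le\lambda^k$, over any field \cite{Massey}. So Theorem \ref{main} gives
$$\sum_k\tilde b_{n-1-k}\,(D-1)^k\le(D-1)^n,$$
an inequality whose two sides are topological. For an isolated singularity it shows that $\mu\le e^n$, where $e$ is the degree of the minimal polynomial of the monodromy on $\widetilde H^{n-1}$. Note also that the total space of the Milnor fibration is homotopy equivalent to the local complement of the hypersurface. Hence given L\^e numbers allow only finitely many local fundamental groups.
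\end{remark}

\section{Milnor classes}\label{s:classes}

Let $M$ be a projective manifold of dimension $n$, and let $Z$ be the reduced hypersurface defined by a section of a line bundle $L$. The total Milnor class is
$${\cal M}(Z)=(-1)^{n-1}\big(c^{FJ}(Z)-c^{SM}(Z)\big),$$
and ${\cal M}_k(Z)$ is its component of dimension $k$. Consider the constructible function $\mu(x)=(-1)^{n-1}(\chi(F_x)-1)$, where $F_x$ is the local Milnor fibre at $x\in Z$. A.~Parusi\'nski and P.~Pragacz proved in \cite{PP} that
\begin{equation}\label{PP}
c(L)\cap{\cal M}(Z)=c_*(\mu),
\end{equation}
where $c_*$ is MacPherson's transformation.

Fix a very ample line bundle $H$ on $M$, which need not be $L$, and put
$$a_k=\int_Z c_1(H)^k\cap\big(c(L)\cap{\cal M}(Z)\big)_k,\qquad\ell_H(Z)=\sum_{k\geq0}(-1)^k(2^{k+1}-1)\,a_k .$$

\begin{proposition}\label{p:global}
Every local equation $f$ of $Z$, at any point, satisfies $D(f)\le1+\ell_H(Z)$.
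\end{proposition}

\begin{proof}
Write
$$\mu=\sum_S(-1)^{\dim S}m_S\,Eu_S,$$
where $S$ runs over finitely many irreducible subvarieties of $Z$ and $Eu_S$ is the local Euler obstruction. Near each point, $\mu$ is the Euler characteristic function of $\phi_f[n-1]$. So $\sum m_S[T^*_SM]$ is locally the characteristic cycle of this perverse sheaf, and $m_S\geq0$.

Embed $M$ in a projective space by means of $H$. Let $\PP_i(S)$ be the $i$-dimensional projective polar cycle of $S$. It is effective or zero, and $\PP_{\dim S}(S)=S$. R.~Piene's formula \cite{Piene} for the Mather classes $c^{Ma}(S)=c_*(Eu_S)$ gives
$$\deg c^{Ma}_k(S)=\sum_{i\geq k}(-1)^{\dim S-i}\binom{i+1}{k+1}\deg\PP_i(S).$$
Set $\ell_i=\sum_Sm_S\deg\PP_i(S)$. By (\ref{PP}) we get $a_k=\sum_i(-1)^i\binom{i+1}{k+1}\ell_i$. The binomial theorem gives
$$\sum_{k\geq0}(-1)^k(2^{k+1}-1)\binom{i+1}{k+1}=(-1)^i,$$
and therefore
$$\ell_H(Z)=\sum_i\ell_i\;\geq\;\sum_Sm_S\deg S .$$
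At any point, $S$ has at most $\deg S$ analytic branches. So the sum of the coefficients of the germ of the characteristic cycle is at most $\ell_H(Z)$. At a singular point of $Z$ we conclude by Lemma \ref{l:length}, and at a smooth point $D(f)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Take $H=L$ and put $d_k=\int_Zc_1(L)^k\cap{\cal M}_k(Z)$. Then $a_k=d_k+d_{k+1}$. The coefficient of $d_k$ in $\ell_L(Z)$ is
$$(-1)^k(2^{k+1}-1)+(-1)^{k-1}(2^k-1)=(-2)^k .$$
So $\ell_L(Z)=\ell(Z)$, and the theorem follows from Proposition \ref{p:global} and Theorem \ref{main}.
\end{proof}

If the singularities of $Z$ are isolated, $\ell(Z)$ is the sum of their Milnor numbers. In general, the proof shows that $\ell(Z)\geq0$, with equality only when $Z$ is smooth.

\section{On the extremal cases}\label{s:extremal}

We first check that the inequalities in Theorem \ref{main} cannot be improved.

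\begin{example}
Let $f=z_1^d+z_2^2+\dots+z_n^2$ with $d\geq2$. Restricting (\ref{loj}) to the $z_1$-axis gives $q(f)\geq d$, while $\sum\lambda^k=d-1$. By (\ref{chain}),
$$q(f)=D(f)=1+\sum_k\lambda^k=d .$$
So the exponent in (i) and the first inequality in (ii) are optimal, already for isolated singularities.
\end{example}

\begin{proposition}
Let $m=\mult f\geq2$, and suppose that $D(f)=m$. This holds, in particular, if $\deg b_f=m$. Then $q(f)=m$ and
$$\sum_k\lambda^k(m-1)^k=(m-1)^n .$$
\end{proposition}

\begin{proof}
The first claims follow from (\ref{chain}) and Lemma \ref{l:minpoly}. Since $J\subset\mm^{m-1}$, Lemma \ref{l:segre} gives $\lambda^k+\gamma^k\geq(m-1)\gamma^{k+1}$, an inequality that goes back to \cite{Massey}. Proposition \ref{p:le} gives the opposite one. So equality holds for each $k$, and we sum as before.
\end{proof}

This applies to every monomial, and to the generic $m\times m$ determinant, for which $b_f=(s+1)\cdots(s+m)$. Hence the bound $\mult f\le D$ and the second inequality in (ii) are also attained, for all $n$ and $D$.

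By (\ref{chain}), a germ with a critical point has $D(f)\geq2$. We finish with the case $D(f)=2$, where the topology determines the analytic type.

\begin{corollary}
For a non-zero germ $f$ with a critical point at the origin, the following conditions are equivalent.
\begin{enumerate}
\item[\rm (a)] In suitable coordinates $f=z_1^2+\dots+z_r^2$ for some $r\geq1$.
\item[\rm (b)] The local Milnor fibres at the critical points near the origin have the rational homology of spheres, all of the same dimension.
\item[\rm (c)] $D(f)=2$.
\item[\rm (d)] $\deg b_f=2$.
\end{enumerate}
\end{corollary}

\begin{proof}
It is classical that (a) implies (b) and (d). By Lemma \ref{l:minpoly}, (d) implies (c).

Assume (b), and let $j$ be the common dimension. Then $\phi_f$ is a single sheaf placed in degree $j$, with stalks of rank one along $\Sigma$. At a critical point the Lefschetz number of the monodromy is zero \cite{AC}. So $T$ acts on every stalk by $(-1)^{j+1}$, and it is a scalar on $\phi_f$. Since $T-1$ factors through $\phi_f$, we get (c).

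Assume (c). Then $\mult f=2$ and $|df|\geq c|f|^{1/2}$. By the splitting lemma we may write
$$f=z_1^2+\dots+z_r^2+g(z_{r+1},\dots,z_n),\qquad g\in\mm^3 .$$
Setting $z_1=\dots=z_r=0$, we find $|dg|\geq c|g|^{1/2}$. If $g$ were non-zero, (\ref{mq}) would give $\mult g\le2$. Hence $g=0$.
\end{proof}

The last step, that the exponent $1/2$ forces a function to be Morse--Bott, is known; see \cite{Feehan}.

\end{document}
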